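\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Conf}{\mathrm{Conf}}

\title[Non-formality at every prime]{Non-formality at every prime for configuration spaces, arrangements and function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arnold showed in 1969 that logarithmic forms embed the cohomology ring of the configuration space of the plane into its de Rham complex, so that this space is formal in characteristic zero.
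In characteristic $p$, Steenrod operations rule out formality of cochains as an $E_\infty$-algebra, but they leave open whether the cup product alone is formal.
We prove that for four or more points it is not, at any prime: the cochains are formal over a commutative ring if and only if that ring is a $\Q$-algebra.
The proof extracts from formality a logarithm for the multiplicative formal group.
The same method shows that the fundamental group of a complex hyperplane arrangement complement is formal in positive characteristic exactly when it is a product of free groups.
It also gives a smooth projective variety that is formal at no prime, and shows that the mod $p$ Galois cochains of a function field over an algebraically closed field of characteristic different from $p$ are formal exactly in dimension at most one.
\end{abstract}

\maketitle

\section{Introduction}

The cochains of a space carry much more structure than its cohomology ring.
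The cup product makes them an associative differential graded (dg) algebra, and it extends to an $E_\infty$-structure which, over the integers, determines nilpotent homotopy types of finite type \cite{Man}.
The part of this structure responsible for Steenrod operations was made explicit by Kaufmann and Medina-Mardones through their cup-$(p,i)$ products \cite{KM}.
In positive degrees these products can never be discarded, since the operation $P^0$ that they represent is the identity for a space and is zero for a strictly commutative algebra.
The meaningful formality question in characteristic $p$ therefore concerns the cup product alone.
We call a space \textit{formal} over a commutative ring $R$ if its cochains and its cohomology are connected by quasi-isomorphisms of associative dg $R$-algebras.

In characteristic zero, two families of formal spaces are fundamental.
The first consists of the ordered configuration spaces $\Conf_k(\C)$ and, more generally, complements of complex hyperplane arrangements \cite{Arn, Bri}.
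The second consists of compact K\"ahler manifolds \cite{DGMS}.
Much less has been known in positive characteristic.
For a given prime, non-formal projective varieties were constructed by Ekedahl \cite{Eke}, and for a given odd prime Matei found an arrangement, depending on that prime, with a non-trivial triple Massey product \cite{Mat}.
Salvatore proved that $\Conf_k(\C)$ is not formal over $\F_2$ for $k \geq 4$, by a cochain computation in the Barratt--Eccles model \cite{Sal}.
In the other direction, Galois weights give partial formality results that improve as $p$ grows \cite{CH, DH}.
For $\Conf_k(\C)$ they leave room for a first higher operation only in arity $p+1$.
To our knowledge, formality of these spaces has remained undecided at every odd prime.

This paper settles the question.
We show in Theorem~\ref{t:conf} that, \textit{for $k \geq 4$, the space $\Conf_k(\C)$ is formal over $R$ if and only if $R$ is a $\Q$-algebra}.
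In characteristic $p$ the obstruction appears by arity $p+1$, for the same four points whatever the prime.

The mechanism is general, and we draw three further conclusions from it.
Theorem~\ref{t:arr} is a classification: \textit{the fundamental group of an arrangement complement is formal over a field of positive characteristic if and only if it is a product of free groups}.
Theorem~\ref{t:proj} exhibits \textit{a single smooth projective variety that is formal over no field of positive characteristic}.

The third conclusion concerns Galois cohomology.
Positselski asked whether the mod $p$ cochains of the absolute Galois group of a field with enough roots of unity are formal \cite{Pos}.
Merkurjev and Scavia showed that every field of characteristic different from $p$ has an extension for which they are not \cite{MS}.
Theorem~\ref{t:gal} shows that no special construction is needed: \textit{formality fails for every function field in at least two variables over a field containing a primitive $p^2$-th root of unity}.
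In particular, it fails for $\C(x,y)$ at every prime.

Our argument uses the group of characters of the fundamental group in place of explicit cup-$(p,i)$ formulae.
This group is multiplicative, whereas its counterpart for the cohomology ring is additive.
Formality identifies the two near the origin, but has no evident reason to respect the group laws, because the cup product does not encode tensor products of local systems.
We show that for the groups above it is forced to respect them along some one-parameter subgroup.
This produces a logarithm, which does not exist in characteristic $p$.

That formality linearizes spaces of representations and their cohomology jump loci is an idea of Goldman--Millson \cite{GM} and Dimca--Papadima--Suciu \cite{DPS1}, in characteristic zero.
The step we add is to apply it to extensions between two moving characters, which controls all cosets of a subtorus and not just the subtorus.
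Recovering a group law from several families of cosets is a classical idea of web geometry, and our use of commuting elements and valuations is inspired by Bogomolov's program \cite{Bog}.

\subsection*{Outline}

Section~\ref{s:prelim} fixes conventions on cochains and minimal models.
In Section~\ref{s:exp} we introduce expansions, the structure on a fundamental group that results from formality, and prove the two lemmas on which everything else rests.
We apply them to arrangements and configuration spaces in Section~\ref{s:arr}, to projective varieties in Section~\ref{s:proj}, and to function fields in Section~\ref{s:gal}.
Section~\ref{s:outlook} lists some questions that we leave open.

\section{Preliminaries} \label{s:prelim}

Throughout, $p$ is a prime and $\F$ is a field of characteristic $p$.

\subsection{Cochains}

Let $\pi$ be a discrete or a profinite group.
In the profinite case all functions on $\pi$ and its powers are required to be locally constant.
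We write $C^\bullet(\pi; \F)$ for the dg algebra of inhomogeneous cochains.
In degree one its structure is given by
\[
(d\alpha)(g,h) = \alpha(g) - \alpha(gh) + \alpha(h), \qquad (\alpha \beta)(g,h) = \alpha(g) \beta(h).
\]
The cohomology ring $H^\bullet(\pi; \F)$ is graded commutative, and $H^1(\pi; \F) = \Hom(\pi, \F)$.
We say that $\pi$ is formal over a ring if its cochains with coefficients in that ring are.

The cochains $C^\bullet(X; \F)$ of a path-connected space $X$ can be computed using the singular simplices with all vertices at a base point.
If $\pi$ is the fundamental group of $X$, recording the classes of consecutive edges defines a morphism of dg algebras
\begin{equation} \label{e:classifying}
C^\bullet(\pi; \F) \to C^\bullet(X; \F)
\end{equation}
which is bijective on $H^1$ and injective on $H^2$.

\begin{example} \label{x:products}
A finite product of finite wedges of circles is formal over every commutative ring.
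Indeed, the normalized cochains of the one-vertex simplicial model of a wedge of circles have zero differential, and the Eilenberg--Zilber shuffle map is a chain equivalence and a morphism of coalgebras.
\end{example}

\subsection{Minimal models}

An $A_\infty$-structure $(m_1, m_2, \dots)$ on a graded vector space $A$ is a square-zero coderivation $b$ of degree one on the tensor coalgebra of the shift $A[1]$.
Its components $b_j$ agree with the $m_j$ up to shift and sign.
An $A_\infty$-morphism $f = (f_1, f_2, \dots)$ is a morphism of these dg coalgebras.

Every dg algebra $C$ over a field has a \textit{minimal model} \cite{Kad, Kel}.
This is an $A_\infty$-structure on $H^\bullet(C)$ with $m_1 = 0$ and $m_2$ the induced product, together with an $A_\infty$-morphism $f \colon C \to H^\bullet(C)$ such that $f_1$ sends each cocycle to its class.
The algebra $C$ is formal if and only if it has a minimal model with $m_j = 0$ for all $j \geq 3$.

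\begin{definition}
A dg algebra is \textit{formal through arity $N$} if it has a minimal model with $m_3 = \dots = m_N = 0$.
\end{definition}

\section{Expansions} \label{s:exp}

In this section we fix a group $\pi$ and abbreviate $H^i(\pi; \F)$ to $H^i$.

\subsection{From formality to expansions}

A \textit{test algebra} is a finite-dimensional associative $\F$-algebra $\n$, without unit and not necessarily commutative, such that $\n^{p+2} = 0$.
The set $1 + \n$ is a group, and $H^\bullet \otimes \n$ is an algebra with product $(a \otimes x)(a' \otimes x') = aa' \otimes xx'$.

\begin{definition} \label{d:expansion}
An \textit{expansion} of $\pi$ over $\F$ is a family of functions
\[
\Phi \colon \Hom(\pi, 1 + \n) \to H^1 \otimes \n,
\]
natural in the test algebra $\n$, such that
\begin{enumerate}
\item $\Phi(\rho) = \rho - 1$ whenever $\n^2 = 0$, and
\item $\Phi(\rho)^2 = 0$ in $H^2 \otimes \n$ for all $\n$ and $\rho$.
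\end{enumerate}
\end{definition}

By naturality, $\Phi$ sends the trivial homomorphism to $0$, and $\Phi(\rho) \equiv \rho - 1$ modulo $\n^2$.

\begin{lemma} \label{l:formal}
Let $C$ be either $C^\bullet(\pi; \F)$, or $C^\bullet(X; \F)$ for a path-connected space $X$ with fundamental group $\pi$.
If $C$ is formal through arity $p+1$, then $\pi$ has an expansion over $\F$.
\end{lemma}

\begin{proof}
For an $A_\infty$-algebra $A$ and $\alpha \in A^1 \otimes \n$, let $E(\alpha) = \sum_{j \geq 0} \alpha^{\otimes j}$, where the coefficients in $\n$ are multiplied in order.
This is a finite sum, and $\alpha$ has degree zero after shifting.
The formulae for a coderivation and for a morphism of tensor coalgebras give
\[
b\,E(\alpha) = E(\alpha) \otimes \Big( \sum_{j \geq 1} b_j(\alpha^{\otimes j}) \Big) \otimes E(\alpha),
\qquad
f\,E(\alpha) = E \Big( \sum_{j \geq 1} f_j(\alpha^{\otimes j}) \Big).
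\]

Choose a minimal model $f \colon C \to H^\bullet(C)$ with $m_3 = \dots = m_{p+1} = 0$.
Given a homomorphism $\rho \colon \pi \to 1 + \n$, regard $\alpha = \rho - 1$ as an element of $C^1 \otimes \n$, using \eqref{e:classifying} in the case of a space.
The identity $\rho(gh) = \rho(g)\rho(h)$ says that $d\alpha + \alpha^2 = 0$, that is, $b\,E(\alpha) = 0$.
Define
\[
\Phi(\rho) = \sum_{j \geq 1} f_j(\alpha^{\otimes j}).
\]
This is natural in $\n$ and satisfies (1).
Since $f$ commutes with $b$, we have $\sum_j b_j(\Phi(\rho)^{\otimes j}) = 0$.
The terms with $j = 1$ or $3 \leq j \leq p+1$ vanish by the choice of model, and those with $j \geq p+2$ vanish because $\n^{p+2} = 0$.
Hence $\Phi(\rho)^2 = 0$ in $H^2(C) \otimes \n$, which contains $H^2 \otimes \n$.
\end{proof}

\subsection{Characters}

For the rest of this section we assume that $\pi$ has an expansion $\Phi$, and derive constraints on it.

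By a \textit{truncated ring} we mean a commutative ring of the form
\[
S = \F[u_1, \dots, u_r] / (u_1, \dots, u_r)^{p+1}.
\]
Its maximal ideal $\m$ is a test algebra, and we call homomorphisms $\chi \colon \pi \to 1 + \m$ \textit{characters}.
Every $s \in 1 + \m$ satisfies $s^{p^2} = 1$.
Each $w \in \Hom(\pi, \Z/p^2)$ therefore defines a character
\[
s^w \colon g \mapsto s^{w(g)}.
\]
We write $\bar w \in H^1$ for the reduction of $w$ modulo $p$.
A \textit{functional} is a linear map $H^1 \to \F$, which we extend $S$-linearly to $H^1 \otimes S$.

\begin{definition}
A functional $\lambda$ \textit{ignores} $w \in \Hom(\pi, \Z/p^2)$ if
\[
\lambda\, \Phi(\chi\, s^w) = \lambda\, \Phi(\chi)
\]
for every truncated ring, every character $\chi$, and every $s \in 1 + \m$.
\end{definition}

The classes ignored by a given functional form a subgroup of $\Hom(\pi, \Z/p^2)$.
The functionals ignoring a given class $w$ form a vector space, which we denote by $N(w)$.
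We will produce elements of $N(w)$ from the following two notions, neither of which refers to $\Phi$.

\begin{definition}
A class $w' \in H^1$ is a \textit{companion} of $w \in \Hom(\pi, \Z/p^2)$ if there is a function $z \colon \pi \to \F[u]/(u^{p+1})$ with
\[
z(gh) = z(g) + (1+u)^{w(g)} z(h) \qquad \text{and} \qquad z \equiv w' \pmod u.
\]
Two functionals $\lambda$ and $\mu$ \textit{commute} if there is a linear map $\theta \colon H^2 \to \F$ with
\[
\theta(aa') = \lambda(a) \mu(a') - \mu(a) \lambda(a') \qquad \text{for all } a, a' \in H^1.
\]
\end{definition}

\begin{example} \label{x:sources}
Consider a homomorphism from $\pi$ to the free group on $x$ and $y$.
Let $w$ and $w'$ be the pullbacks of the exponent sums of $x$ and of $y$.
Then $w'$ is a companion of $w$, with $z$ the upper right entry of the representation
\[
x \mapsto \begin{pmatrix} 1+u & 0 \\ 0 & 1 \end{pmatrix}, \qquad
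y \mapsto \begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}.
\]
If two elements of $\pi$ commute, then so do the functionals given by evaluation on them.
In this case $\theta$ is restriction along $\Z^2 \to \pi$ followed by evaluation on the fundamental class of the torus.
\end{example}

\begin{lemma} \label{l:key}
Let $w'$ be a companion of $w$.
Suppose that $\lambda$ commutes with functionals $\mu_1$ and $\mu_2$ such that
\[
\det \begin{pmatrix} \mu_1(\bar w) & \mu_1(w') \\ \mu_2(\bar w) & \mu_2(w') \end{pmatrix} \neq 0.
\]
Then $\lambda$ ignores $w$.
\end{lemma}

\begin{proof}
We may assume that $s = 1 + u$, where $u$ is one of the variables of $S$ and $\chi$ does not involve $u$.
The general case follows from naturality, by adjoining a new variable $u$ and then substituting $s - 1$ for it.

Let $\n$ be the algebra of upper triangular $2 \times 2$ matrices over $S$ with diagonal entries in $\m$.
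An element of $\n^j$ has diagonal entries in $\m^j$ and upper right entry in $\m^{j-1}$, so $\n$ is a test algebra.
With $z$ as in the definition of a companion,
\[
\rho = \chi \cdot \begin{pmatrix} s^w & z \\ 0 & 1 \end{pmatrix}
\]
is a homomorphism $\pi \to 1 + \n$.
Write
\[
\Phi(\rho) = \begin{pmatrix} a_1 & c \\ 0 & a_2 \end{pmatrix}, \qquad a_1, a_2 \in H^1 \otimes \m, \quad c \in H^1 \otimes S.
\]
The two diagonal entries are algebra morphisms $\n \to \m$, so $a_1 = \Phi(\chi s^w)$ and $a_2 = \Phi(\chi)$.
The constant term of the upper right entry is a morphism from $\n$ to $\F$ with the zero product, so $c \equiv w'$ modulo $\m$.

Setting $u = 0$ identifies $a_1$ with $a_2$, and $a_1 - a_2 \equiv u \bar w$ modulo $\m^2$.
Therefore
\[
a_1 - a_2 = u\, \delta \qquad \text{with} \qquad \delta \equiv \bar w \pmod{\m}.
\]
Since $S$ is commutative and $H^\bullet$ is graded commutative, the upper right entry of the equation $\Phi(\rho)^2 = 0$ reads
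\[
0 = a_1 c + c\, a_2 = (a_1 - a_2)\, c.
\]
As $\lambda$ commutes with $\mu_i$, we obtain in $S$ the equations
\[
\mu_i(c) \cdot \lambda(a_1 - a_2) - \mu_i(\delta) \cdot u \lambda(c) = 0, \qquad i = 1, 2.
\]
They form a linear system in the two unknowns $\lambda(a_1 - a_2)$ and $u\lambda(c)$.
By hypothesis its matrix is invertible modulo $\m$, hence invertible over the local ring $S$.
We conclude that $\lambda(a_1 - a_2) = 0$.
\end{proof}

\subsection{The logarithm}

Let $S$ be the truncated ring on two variables $u$ and $v$, and put $s = 1 + u$ and $t = 1 + v$.
The failure of $\Phi$ to turn products of characters into sums is measured by
\[
B(w_1, w_2) = \Phi(s^{w_1} t^{w_2}) - \Phi(s^{w_1}) - \Phi(t^{w_2}) \in H^1 \otimes \m.
\]
If $\lambda$ ignores $w_1$ or $w_2$, then $\lambda B(w_1, w_2) = 0$.
The next lemma is the source of all our obstructions.

\begin{lemma} \label{l:log}
If $\lambda(\bar w) \neq 0$, then $\lambda B(w, w) \neq 0$.
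\end{lemma}

\begin{proof}
Write $\lambda \Phi(s^w) = L(u)$ with $L(u) = \ell_1 u + \dots + \ell_p u^p$, so that $\ell_1 = \lambda(\bar w)$.
By naturality,
\[
\lambda B(w,w) = L(u + v + uv) - L(u) - L(v).
\]
Suppose that this vanishes in $S$.
The coefficients of $u^i v$ for $0 \leq i \leq p-1$ give $(1+u) L'(u) \equiv \ell_1$ modulo $u^p$.
Hence $j \ell_j = (-1)^{j-1} \ell_1$ for $1 \leq j \leq p$, and the case $j = p$ gives $\ell_1 = 0$.
\end{proof}

\begin{proposition} \label{p:cycle}
Suppose that $w_1 + \dots + w_m = 0$ in $\Hom(\pi, \Z/p^2)$.
If a functional $\lambda$ belongs to $N(w_1) + N(w_j)$ for each $j \geq 2$, then $\lambda(\bar w_1) = 0$.
\end{proposition}

\begin{proof}
For a character $\chi$ with values in $S$, set
\[
D(\chi) = \lambda \big( \Phi(\chi s^{w_1}) - \Phi(\chi) \big).
\]
Fix $j \geq 2$ and write $\lambda = \lambda' + \lambda''$ with $\lambda' \in N(w_1)$ and $\lambda'' \in N(w_j)$.
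The summand $\lambda'$ contributes nothing to $D$, and the contribution of $\lambda''$ is unchanged when $\chi$ is multiplied by $t^{w_j}$.
So $D(\chi t^{w_j}) = D(\chi)$ for all $\chi$ and all $j \geq 2$.
It follows that
\[
D(t^{w_1}) = D(t^{w_1} t^{w_2} \cdots t^{w_m}) = D(1).
\]
This says that $\lambda B(w_1, w_1) = 0$, and Lemma~\ref{l:log} applies.
\end{proof}

\section{Arrangements and configuration spaces} \label{s:arr}

In this section we decide which arrangement groups are formal in positive characteristic, and then specialize to the braid arrangement.

\subsection{Hyperplane arrangements}

Let $\mathcal A$ be a finite non-empty set of hyperplanes in $\CP^d$ with $d \geq 2$.
Let $M$ be its complement and $\pi$ the fundamental group of $M$.
Affine arrangements are included by adding the hyperplane at infinity.

The \textit{incidence graph} of $\mathcal A$ has a vertex for each hyperplane and a vertex for each subspace of codimension two lying in at least three hyperplanes.
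Its edges record the inclusions of these subspaces into the hyperplanes.

\begin{theorem} \label{t:arr}
If the incidence graph of $\mathcal A$ contains a cycle, then neither $C^\bullet(M; \F)$ nor $C^\bullet(\pi; \F)$ is formal through arity $p+1$.
Moreover, the following are equivalent:
\begin{enumerate}
\item $\pi$ is formal over some field of positive characteristic,
\item the incidence graph of $\mathcal A$ has no cycles,
\item $\pi$ is a finite product of finitely generated free groups,
\item $\pi$ is formal over every commutative ring.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{l:formal}, the first claim follows if we show that a cycle prevents $\pi$ from having an expansion.
Intersecting with a generic plane preserves the incidence graph and, by Zariski's theorem, the fundamental group.
We may therefore assume that $\mathcal A$ consists of lines in $\CP^2$.

The group $H_1(M; \Z)$ is generated by the meridians of the lines, subject only to the relation that their sum is zero.
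Let $\lambda_\ell$ be the functional given by evaluation on the meridian of $\ell$, so that $\sum_\ell \lambda_\ell = 0$.
For distinct lines $\ell$ and $\ell'$, let $[\ell, \ell']$ be the class with value $1$ on the meridian of $\ell$, value $-1$ on that of $\ell'$, and value $0$ on the others.

Assume that $\pi$ has an expansion.
Let $P$ be a point lying on distinct lines $k_0, k_1, k_2$ of $\mathcal A$.
We claim that
\begin{equation} \label{e:lines}
\lambda_\ell \in N\big([k_1, k_0]\big) \quad \text{for every line } \ell \in \mathcal A \text{ not containing } P.
\end{equation}
Projection from $P$ maps $M$ to a projective line with the three points corresponding to $k_0$, $k_1$ and $k_2$ removed.
The fundamental group of the target is free on loops around the last two.
By Example~\ref{x:sources}, the class $w' = [k_2, k_0]$ is a companion of $w = [k_1, k_0]$.

For $i = 1, 2$ let $Q_i = \ell \cap k_i$, and let $\mu_i$ be the sum of the functionals of all lines of $\mathcal A$ through $Q_i$.
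The circle acts by scalars on the intersection of $M$ with a small ball centered at $Q_i$.
An orbit is central in the fundamental group of this intersection, so it commutes with a meridian of $\ell$.
Its homology class is the sum of the meridians of the lines through $Q_i$.
Hence $\lambda_\ell$ commutes with $\mu_i$.
Since $Q_i \neq P$, the only one of $k_0, k_1, k_2$ passing through $Q_i$ is $k_i$.
The matrix in Lemma~\ref{l:key} is therefore the identity, and \eqref{e:lines} follows.

A cycle in the incidence graph consists of distinct lines $\ell_1, \dots, \ell_m$ and distinct points $P_j = \ell_j \cap \ell_{j+1}$, with indices modulo $m$, each lying on at least three lines.
The classes $w_j = [\ell_j, \ell_{j+1}]$ add up to zero.
Fix $j \geq 2$.
By \eqref{e:lines}, the space $N(w_1) + N(w_j)$ contains $\lambda_\ell$ for every line $\ell$ that misses $P_1$ or $P_j$.
At most one line contains both points, and $\sum_\ell \lambda_\ell = 0$, so this space contains $\lambda_\ell$ for all $\ell$.
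Proposition~\ref{p:cycle} now gives $\lambda_{\ell_1}(\bar w_1) = 0$, whereas this value is $1$.
This proves the first claim, and with it that (1) implies (2).

That (2) implies (3) is a theorem of Fan \cite{Fan}: a line arrangement with no cycle of lines and multiple points has a product of free groups as fundamental group.
Example~\ref{x:products} shows that (3) implies (4), and (4) clearly implies (1).
\end{proof}

The implication from (3) to (2), which we obtain here as a by-product, was first proved by other methods in \cite{ELST}.

\subsection{Configuration spaces}

The space $\Conf_k(\C)$ is the complement in $\C^k$ of the hyperplanes $H_{ij} = \{x_i = x_j\}$.
Its fundamental group is the pure braid group $P_k$, and its integral cohomology is free \cite{Arn}.

\begin{theorem} \label{t:conf}
Let $R$ be a commutative ring.
The space $\Conf_k(\C)$ is formal over $R$ if and only if $k \leq 3$ or $R$ is a $\Q$-algebra.
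For $k \geq 4$, its cochains over a field of characteristic $p$ are not formal through arity $p+1$.
\end{theorem}

\begin{proof}
For $k \geq 4$, the hyperplanes $H_{12}$, $H_{13}$ and $H_{14}$ and the subspaces
\[
\{x_1 = x_2 = x_3\}, \qquad \{x_1 = x_3 = x_4\}, \qquad \{x_1 = x_4 = x_2\}
\]
form a cycle in the incidence graph.
The second statement thus follows from Theorem~\ref{t:arr}.

Formality of $\Conf_k(\C)$ is preserved by any extension of scalars.
To see this, use a finite simplicial model, so that cochains and cohomology are both bounded complexes of finitely generated free modules.
Formality is witnessed by quasi-isomorphisms to them from a cofibrant dg algebra.
The underlying complex of the latter is cofibrant, so both maps are chain homotopy equivalences and remain such after extending scalars.

If $R$ is not a $\Q$-algebra, then some prime lies in a maximal ideal, and $R$ maps to a field of positive characteristic.
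Formality over $R$ then fails for $k \geq 4$.
On the other hand, Arnold's logarithmic forms \cite{Arn} and Sullivan's descent theorem \cite{Sul} give formality over $\Q$, hence over every $\Q$-algebra.
Finally, for $k \leq 3$ the space is homotopy equivalent to a point, to $S^1$, or to $S^1 \times (S^1 \vee S^1)$, and Example~\ref{x:products} applies.
\end{proof}

\begin{remark}
The argument also shows that the Kontsevich integral of pure braids has no multiplicative analogue in positive characteristic.
Let $x_{ij}$ be the standard generators of $P_k$, with dual classes $\omega_{ij} \in H^1$.
The algebra of horizontal chord diagrams is generated by symbols $t_{ij}$, subject to the relations expressing that $\big(\sum \omega_{ij} \otimes t_{ij}\big)^2 = 0$.
Suppose that $Z$ is an isomorphism of complete augmented algebras from the completion of $\F[P_k]$ to the completion of this algebra, with $Z(x_{ij}) = 1 + t_{ij} + \cdots$.
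Then $\Phi(\rho) = \sum \omega_{ij} \otimes \rho(Z^{-1} t_{ij})$ is an expansion.
We have seen that none exists for $k \geq 4$.
\end{remark}

\section{Projective varieties} \label{s:proj}

In this section we show that the formality theorem of \cite{DGMS} can fail at all primes for one and the same variety.

Let $f \colon Y \to E$ be a branched double cover of a complex elliptic curve by a curve of genus two.
Write $\Pi = \pi_1(Y)$, and let $\varphi \colon \Pi \to \pi_1(E) = \Z^2$ be the induced surjection.
Let $V$ be a smooth fiber of the map
\[
Y^4 \to E, \qquad (y_1, y_2, y_3, y_4) \mapsto f(y_1) + f(y_2) + f(y_3) + f(y_4).
\]
Dimca, Papadima and Suciu proved in \cite{DPS2} that $V$ is a connected smooth projective threefold with fundamental group
\[
\pi = \Big\{ (g_1, g_2, g_3, g_4) \in \Pi^4 \ \Big|\ \sum_j \varphi(g_j) = 0 \Big\}.
\]

\begin{theorem} \label{t:proj}
For every prime $p$ and every field $\F$ of characteristic $p$, the dg algebra $C^\bullet(V; \F)$ is not formal through arity $p+1$.
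\end{theorem}

\begin{proof}
By Lemma~\ref{l:formal} it suffices to derive a contradiction from an expansion of $\pi$.
Let $w \colon \Pi \to \Z$ be the first coordinate of $\varphi$, a primitive class.
The group $\Pi$ surjects onto a free group of rank two, and its automorphisms act transitively on primitive classes.
So there is a surjection from $\Pi$ to the free group on $x$ and $y$ under which $w$ is the exponent sum of $x$.
Let $w'$ be the exponent sum of $y$, and let $\tilde x, \tilde y \in \Pi$ be lifts of the generators.

Denote by $w_j$ and $w'_j$ the pullbacks of these classes to $\pi$ along the $j$-th projection.
Then $w'_j$ is a companion of $w_j$, and $w_1 + w_2 + w_3 + w_4 = 0$.

For $g \in \Pi$ and $a \neq b$, let $g_{ab} \in \pi$ have $g$ in position $a$, its inverse in position $b$, and the identity elsewhere.
Let $\lambda_{ab}$ be evaluation on $\tilde x_{ab}$.
If $\{a, b, j, c\} = \{1,2,3,4\}$, then $\tilde x_{ab}$ commutes with $\tilde x_{jc}$ and $\tilde y_{jc}$.
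The values of $w_j$ and $w'_j$ on these two elements form the identity matrix.
By Lemma~\ref{l:key},
\[
\lambda_{ab} \in N(w_j) \quad \text{whenever } j \notin \{a, b\}.
\]
Thus $\lambda_{12}$ lies in $N(w_3)$ and in $N(w_4)$, and $\lambda_{12} = \lambda_{32} + \lambda_{13}$ lies in $N(w_1) + N(w_2)$.
Since $\lambda_{12}(\bar w_1) = 1$, this contradicts Proposition~\ref{p:cycle}.
\end{proof}

The proof uses only the fundamental group.
By the Lefschetz hyperplane theorem, it also applies to the surfaces obtained as smooth hyperplane sections of $V$.

\section{Function fields} \label{s:gal}

In this section $k$ is a field of characteristic different from $p$ containing a primitive $p^2$-th root of unity.
We let $K$ be a finitely generated extension of $k$ of transcendence degree at least two, and $\pi$ its absolute Galois group.

\subsection{Kummer classes and residues}

Fixing the root of unity, Kummer theory gives compatible identifications
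\[
\Hom(\pi, \Z/p^2) = K^\times / K^{\times p^2}, \qquad H^1(\pi; \F) = K^\times \otimes_\Z \F.
\]
We write $(f)$ for the class of $f \in K^\times$ in either group.

\begin{lemma} \label{l:steinberg}
If $f \in K^\times$ is not a $p$-th power, then $(1-f)$ is a companion of $(f)$.
\end{lemma}

\begin{proof}
The character $w = (f)$ maps onto $\Z/p^2$, and its kernel is the absolute Galois group of $L = K(\xi)$, where $\xi^{p^2} = f$.
Consider the $\pi$-module $\F_p[\Z/p^2] = \F_p[u]/(u^{p^2})$, on which $g$ acts by $(1+u)^{w(g)}$.
By Shapiro's lemma its first cohomology is $L^\times / L^{\times p}$.
Reduction modulo $u$ induces the corestriction, which is the norm map to $K^\times / K^{\times p}$.
The norm of $1 - \xi$ is $1 - f$.
A cocycle representing $1 - \xi$, reduced modulo $u^{p+1}$, is therefore the required function $z$.
\end{proof}

Let $X$ be a normal projective model of $K$ over $k$.
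A prime divisor $D$ of $X$ defines a discrete valuation $v_D$ on $K$, and hence a functional, which we denote by the same symbol.

\begin{lemma} \label{l:units}
Suppose that $\pi$ has an expansion.
If $v_D(f) = 0$, then $v_D$ ignores $(f)$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the residue field of $v_D$ and choose a uniformizer $\varpi$.
For $g \in K^\times$ let $\hat g \in \kappa^\times$ be the residue of $g \varpi^{-v_D(g)}$.
The residue map $H^2(\pi; \F_p) \to \kappa^\times / \kappa^{\times p}$ is given on products of Kummer classes by the tame symbol \cite[Chapter~7]{GS}.
Since $-1$ is a $p$-th power in $k$, it sends $(g)(h)$, up to a fixed sign, to
\[
v_D(g)\, (\hat h) - v_D(h)\, (\hat g).
\]
Consequently, for every discrete valuation $\nu$ of $\kappa$, the functional $v_D$ commutes with the functional $(g) \mapsto \nu(\hat g)$.

Call a unit $g$ at $D$ \textit{good} if $\kappa$ has discrete valuations $\nu$ and $\nu'$ with $\nu(\hat g) = 1$ and $\nu'(1 - \hat g) = 1$.
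In that case $g$ is not a $p$-th power, $1 - g$ is a unit at $D$, and $\nu(1 - \hat g) = \nu'(\hat g) = 0$.
By Lemmas~\ref{l:steinberg} and~\ref{l:key}, $v_D$ ignores the class of every good unit.

It remains to write $f$ as a product of good units.
The field $\kappa$ is finitely generated of transcendence degree at least one over $k$.
It therefore has four inequivalent discrete valuations $\nu_1, \dots, \nu_4$ with value group $\Z$.
By weak approximation there is $\gamma \in \kappa^\times$ with
\[
\nu_1(\gamma) = \nu_2(1 - \gamma) = \nu_3(\hat f / \gamma) = \nu_4(1 - \hat f / \gamma) = 1,
\]
since each condition is open and non-empty for the corresponding topology.
If $g$ is a unit at $D$ with residue $\gamma$, then both $g$ and $f/g$ are good.
\end{proof}

\subsection{Galois cochains}

The relation among meridians used in Section~\ref{s:arr} is now replaced by the fact that principal divisors have degree zero.

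\begin{theorem} \label{t:gal}
Let $k$ be a field of characteristic different from $p$ containing a primitive $p^2$-th root of unity.
Let $\pi$ be the absolute Galois group of a finitely generated extension of $k$ of transcendence degree at least two.
Then $C^\bullet(\pi; \F)$ is not formal through arity $p+1$.
\end{theorem}

\begin{proof}
By Lemma~\ref{l:formal} it suffices to derive a contradiction from an expansion.
Fix a projective embedding of $X$.
Let $d(D)$ be the degree of $D$ divided by the greatest common divisor of the degrees of all prime divisors.
Then $d(D_0)$ is prime to $p$ for some $D_0$, and
\begin{equation} \label{e:degree}
\sum_D d(D)\, v_D(a) = 0 \qquad \text{for every } a \in H^1,
\end{equation}
where only finitely many terms are non-zero.

Choose $f_1 \in K^\times$ with $v_{D_0}(f_1) = 1$.
By weak approximation, choose $f_2 \in K^\times$ with $v_{D_0}(f_2) = 1$ that is a unit at all other zeros and poles of $f_1$.
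Put $w_i = (f_i)$.

For each $D \neq D_0$, one of $f_1$ and $f_2$ is a unit at $D$, so $v_D B(w_1, w_2) = 0$ by Lemma~\ref{l:units}.
Applying \eqref{e:degree} to the coefficients of $B(w_1, w_2)$ gives $v_{D_0} B(w_1, w_2) = 0$.
Since $f_2 / f_1$ is a unit at $D_0$, the functional $v_{D_0}$ ignores $w_2 - w_1$.
Therefore
\[
v_{D_0} B(w_1, w_1) = v_{D_0} B(w_1, w_2) = 0.
\]
This contradicts Lemma~\ref{l:log}, because $v_{D_0}(\bar w_1) = 1$.
\end{proof}

\begin{remark}
For algebraically closed $k$ the hypothesis on the transcendence degree is sharp.
In transcendence degree at most one, Tsen's theorem gives $H^i = 0$ for $i \geq 2$.
The higher operations of a strictly unital minimal model then vanish for degree reasons, so the Galois cochains are formal.
\end{remark}

\section{Outlook} \label{s:outlook}

Our obstruction lives on the fundamental group, so it says nothing about the simply connected spaces $\Conf_k(\R^n)$ with $n \geq 3$.
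Salvatore proved that they are formal over every ring when $k \leq n$ \cite{Sal}, and we do not know whether they remain so for large $k$.
Their cohomology is generated in degree $n-1$, where $P^0$ is represented by the cup-$\big(p, (n-1)(p-1)\big)$ product of \cite{KM}.
An extension of our argument would presumably have to recover higher commutativity homotopies for tensor products of local systems, and not only the group law.

The spaces $\Conf_k(\C)$ are homotopy equivalent to the components of the little disks operad.
Theorem~\ref{t:conf} excludes, in positive characteristic, any formality of this operad that respects the cup product.
It does not address the chain operad with both its coproducts and its symmetric group actions forgotten.

Finally, the obstruction of Theorem~\ref{t:gal} involves characters depending on several parameters, and we have not expressed it as a Massey product of scalar classes.
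In particular, we make no claim about the Massey vanishing conjecture of Min\'a\v{c} and T\^an.

\begin{thebibliography}{DGMS75}

\bibitem[Arn69]{Arn}
V.~I.~Arnold, \textit{The cohomology ring of the colored braid group}, Math. Notes 5 (1969).

\bibitem[Bog91]{Bog}
F.~A.~Bogomolov, \textit{On two conjectures in birational algebraic geometry}, Algebraic geometry and analytic geometry (Tokyo, 1990), Springer, 1991.

\bibitem[Bri73]{Bri}
E.~Brieskorn, \textit{Sur les groupes de tresses}, S\'eminaire Bourbaki 1971/72, Lecture Notes in Math. 317, Springer, 1973.

\bibitem[CH22]{CH}
J.~Cirici and G.~Horel, \textit{\'Etale cohomology, purity and formality with torsion coefficients}, J. Topol. 15 (2022).

\bibitem[DGMS75]{DGMS}
P.~Deligne, P.~Griffiths, J.~Morgan and D.~Sullivan, \textit{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975).

\bibitem[DH21]{DH}
G.~C.~Drummond-Cole and G.~Horel, \textit{Homotopy transfer and formality}, Ann. Inst. Fourier 71 (2021).

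\bibitem[DPS09a]{DPS1}
A.~Dimca, \c{S}.~Papadima and A.~I.~Suciu, \textit{Topology and geometry of cohomology jump loci}, Duke Math. J. 148 (2009).

\bibitem[DPS09b]{DPS2}
A.~Dimca, \c{S}.~Papadima and A.~I.~Suciu, \textit{Non-finiteness properties of fundamental groups of smooth projective varieties}, J. Reine Angew. Math. 629 (2009).

\bibitem[Eke86]{Eke}
T.~Ekedahl, \textit{Two examples of smooth projective varieties with non-zero Massey products}, Lecture Notes in Math. 1183, Springer, 1986.

\bibitem[ELST10]{ELST}
M.~Eliyahu, E.~Liberman, M.~Schaps and M.~Teicher, \textit{The characterization of a line arrangement whose fundamental group of the complement is a direct sum of free groups}, Algebr. Geom. Topol. 10 (2010).

\bibitem[Fan97]{Fan}
K.-M.~Fan, \textit{Direct product of free groups as the fundamental group of the complement of a union of lines}, Michigan Math. J. 44 (1997).

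\bibitem[GM88]{GM}
W.~M.~Goldman and J.~J.~Millson, \textit{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).

\bibitem[GS06]{GS}
P.~Gille and T.~Szamuely, \textit{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem[Kad80]{Kad}
T.~Kadeishvili, \textit{On the homology theory of fibre spaces}, Russian Math. Surveys 35 (1980).

\bibitem[Kel01]{Kel}
B.~Keller, \textit{Introduction to $A$-infinity algebras and modules}, Homology Homotopy Appl. 3 (2001).

\bibitem[KM21]{KM}
R.~M.~Kaufmann and A.~M.~Medina-Mardones, \textit{Cochain level May--Steenrod operations}, Forum Math. 33 (2021).

\bibitem[Man06]{Man}
M.~A.~Mandell, \textit{Cochains and homotopy type}, Publ. Math. IH\'ES 103 (2006).

\bibitem[Mat06]{Mat}
D.~Matei, \textit{Massey products of complex hypersurface complements}, Adv. Stud. Pure Math. 43, Math. Soc. Japan, 2006.

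\bibitem[MS23]{MS}
A.~Merkurjev and F.~Scavia, \textit{Non-formality of Galois cohomology modulo all primes}, arXiv preprint, 2023.

\bibitem[Pos17]{Pos}
L.~Positselski, \textit{Koszulity of cohomology $=$ $K(\pi,1)$-ness $+$ quasi-formality}, J. Algebra 483 (2017).

\bibitem[Sal20]{Sal}
P.~Salvatore, \textit{Non-formality of planar configuration spaces in characteristic 2}, Int. Math. Res. Not. (2020).

\bibitem[Sul77]{Sul}
D.~Sullivan, \textit{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977).

\end{thebibliography}

\end{document}
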